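\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\ii}{{\imath}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title{Frozen eigenvalues of Hamiltonian matrices and transformerless
realizations of positive real functions with $\mathcal O(n\log n)$ elements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The number of elements needed to realize a passive impedance without transformers is studied. The Bott--Duffin procedure of 1949 and its refinements use a number of elements that grows exponentially with the degree $n$. It is shown that a series-parallel network with at most $7(n+1)\log_2n+2$ inductors and capacitors and at most $n+1$ resistors always suffices. This is optimal up to a factor of order $\log n$. The proof moves all eigenvalues of the associated Hamiltonian matrix to the imaginary axis, freezes them there, and removes half of them at a time.
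\end{abstract}

\section{Introduction}
We study the realization of a real rational function
\begin{equation}\label{imp}
Z(s)=\frac{a(s)}{b(s)}\not\equiv0,\qquad n=\deg Z=\max\{\deg a,\deg b\},
\end{equation}
as the impedance of a two-terminal network. The real polynomials $a,b$ are taken coprime, and $b$ has a positive leading coefficient. The admissible elements are resistors, inductors and capacitors, with impedances $R$, $Ls$ and $1/(Cs)$, where $R,L,C>0$. Inductors and capacitors are called \emph{reactive}. A network is \emph{series-parallel} if it is built from single elements by repeated series and parallel connections.

Our aim is to determine how fast the number of elements has to grow with $n$. We approach this question through the eigenvalues of the \emph{Hamiltonian matrix} of $Z$. If $Z(s)=D+C(sI-A)^{-1}B$ is a minimal state space realization with $D>0$, this matrix is
\begin{equation}\label{ham}
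H=\begin{bmatrix}F&G\\-K&-F^T\end{bmatrix},\qquad
F=A-\frac{BC}{2D},\quad G=\frac{BB^T}{2D},\quad K=\frac{C^TC}{2D}.
\end{equation}

The question comes from classical circuit theory. The impedance of a network is \emph{positive real}, i.e., it is analytic with $\re Z(s)\ge0$ for $\re s>0$. Brune \cite{Bru31} proved the converse with $\mathcal O(n)$ elements, but his networks contain perfectly coupled coils. Bott and Duffin showed that such transformers can be avoided.

\begin{theorem}[\cite{BotD49}]\label{thm:BD}
Every positive real function \eqref{imp} is the impedance of a series-parallel network of resistors, inductors and capacitors.
\end{theorem}

One cycle of their procedure uses six reactive elements, lowers the degree by two, and leaves \emph{two} functions to be realized. For $n=2r$ it therefore needs up to $6(2^r-1)$ reactive elements. The bridge networks of Reza, Pantell, Fialkow and Gerst \cite{FiaG55,Pan54,Rez54} save one element per cycle, which gives $5(2^r-1)$. On the other side, every realization needs at least $n$ reactive elements, because each of them contributes at most one state variable.

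Whether the exponential growth is necessary is the quantitative form of the minimality problem of transformerless synthesis, see \cite{Hug17,HugMS18,Kal10}. A single cycle cannot be improved in general. For functions of degree two, Hughes and Smith \cite{HugS14} showed that six reactive elements may be needed in a series-parallel network, and Hughes \cite{Hug17} showed that five may be needed in an arbitrary network. The latter paper also records that the general procedures have not been improved since the 1950s. We know of no subexponential bound that holds for all positive real functions of degree $n$.

The problem also arises in mechanics. Springs, dampers and inerters correspond to the three electrical elements, while transformers correspond to levers, see \cite{Smi02}. A bound on the number of elements is thus a bound on the hardware needed for a passive mechanical controller without levers.

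The main classical alternative to the Bott--Duffin procedure is due to Miyata \cite{Miy55}, see also Kuh \cite{Kuh55}. It writes $\re Z(\ii\omega)$, where $\ii=\sqrt{-1}$, as a sum of simpler nonnegative functions and realizes the summands separately. If the numerator of $\re Z(\ii\omega)$ has nonnegative coefficients, then $\mathcal O(n^2)$ elements suffice. Otherwise a surplus factor is needed to make the coefficients nonnegative. Its degree is not bounded in terms of $n$, and no such factor exists if the real part vanishes at some $\omega>0$. So the difficult case is the one in which $H$ has eigenvalues on or near the imaginary axis.

Mehrmann and Xu \cite{MehX23} described the extremal solutions of Riccati inequalities by pushing the eigenvalues of $H$ to the imaginary axis with semidefinite perturbations and freezing them there, until a vertex is reached at which all eigenvalues are imaginary. We use this idea to make the difficult case the only case. We write $Z$ as a sum of two such vertex functions and afterwards apply only operations that keep the remaining eigenvalues frozen. A monotone index then shows that one splitting removes the upper half of the eigenvalues from one summand and the lower half from the other. The result, Theorem~\ref{thm:main}, is that Theorem~\ref{thm:BD} holds with at most
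\[
7(n+1)\lfloor\log_2n\rfloor+2\quad\mbox{reactive elements and}\quad n+1\quad\mbox{resistors}.
\]
No assumption is made on the location of poles, zeros or eigenvalues.

The individual operations are classical. They are Miyata's splitting of the real part, the complementary pair of Butterworth filters, and zero shifting in ladder networks \cite{Gui57}. The closest earlier result on ladders is Fujisawa's criterion \cite{Fuj55} for realizability by a low-pass ladder that ends in a resistor. What we add is a phase condition under which a prescribed part of the eigenvalues can be removed, and a splitting of degree $n+1$ that enforces this condition in both summands.

Section~\ref{sec:classical} collects the classical facts and carries out the reduction to vertex functions. Section~\ref{sec:removal} develops the removal of frozen eigenvalues and proves the bounds.

\section{Classical synthesis theory}\label{sec:classical}
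This section fixes the notation and recalls the elementary operations on positive real functions. For a real rational function $p$ we set $p^*(s)=p(-s)$. A real polynomial is \emph{Hurwitz} if all its roots have negative real part. The zero function is not counted as positive real.

\begin{proposition}[\cite{Bru31,Gui57}]\label{prop:brune}
Let $W$ be a rational positive real function.
\begin{enumerate}
\item[a.] We have $\re W(s)>0$ for $\re s>0$, and $1/W(s)$ and $W(1/s)$ are positive real.
\item[b.] All poles of $W$ in $\ii\mathbb R\cup\{\infty\}$ are simple. The principal parts at $\infty$, at $0$, and at a pair $\pm\ii\omega_0$ with $\omega_0>0$ have the forms
\begin{equation}\label{parts}
\lambda s,\qquad \frac{\lambda}{s},\qquad \frac{\lambda s}{s^2+\omega_0^2},\qquad\mbox{with }\lambda>0.
\end{equation}
If $P$ is one of these principal parts and $0\le\tau\le1$, then $W-\tau P$ is positive real or zero.
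\end{enumerate}
\end{proposition}

The passage from $W$ to $W-\tau P$ is called a \emph{full removal} if $\tau=1$ and a \emph{partial removal} if $0<\tau<1$. It splits off a series branch if $W$ is an impedance and a parallel branch if $W$ is an admittance. The branch has one reactive element in the first two cases of \eqref{parts} and two in the third. A finite sequence of removals and inversions is called a \emph{ladder}. If the function left by a ladder has a series-parallel realization, then so does the original function.

\subsection{Spectral zeros and removal of poles}
For a positive real function $W=a/b$ of degree $n$ we define the even polynomial
\[
\Phi_W=ab^*+a^*b,\qquad\mbox{so that}\qquad W+W^*=\frac{\Phi_W}{bb^*}.
\]
It is determined up to a positive factor and is nonnegative on $\ii\mathbb R$. If $\Phi_W\not\equiv0$, then the \emph{spectral zeros} of $W$ are the roots of $\Phi_W$, together with $\infty$ counted $2n-\deg\Phi_W$ times. When the matrix \eqref{ham} is defined, they are its eigenvalues.

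\begin{lemma}\label{lem:remove}
Let $W=a/b$ be positive real with $\Phi_W\not\equiv0$.
\begin{enumerate}
\item[a.] The functions $W$ and $1/W$ have the same spectral zeros.
\item[b.] Each of the points $0$ and $\infty$ is a spectral zero if and only if $W$ or $1/W$ has a pole there.
\item[c.] A full removal at $\infty$, $0$ or $\pm\ii\omega_0$ lowers the degree by $1$, $1$ or $2$, respectively. It divides $b$ by $1$, $s$ or $s^2+\omega_0^2$, and it divides $\Phi_W$ by $1$, $-s^2$ or $(s^2+\omega_0^2)^2$.
\item[d.] A partial removal changes neither the degree, nor $b$, nor $\Phi_W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part a.\ holds because $\Phi_W$ is symmetric in $a$ and $b$. Let $a_j,b_j$ be the coefficients of $s^j$ in $a,b$. The coefficients of $s^0$ and $s^{2n}$ in $\Phi_W$ are $2a_0b_0$ and $2(-1)^na_nb_n$, which gives b. The degree of $W$ is its number of poles in $\mathbb C\cup\{\infty\}$, and the roots of $b$ are the finite poles. Since the functions \eqref{parts} are odd, a removal does not change $W+W^*=\Phi_W/(bb^*)$. This gives c.\ and d.
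\end{proof}

We also need the well-known construction of a positive real function from its real part, see \cite{Gui57}.

\begin{lemma}\label{lem:real}
Let $b$ be Hurwitz of degree $n$, and let $p\not\equiv0$ be an even real polynomial of degree at most $2n$ that is nonnegative on $\ii\mathbb R$. Then there is a unique real polynomial $a$ of degree at most $n$ with $ab^*+a^*b=p$, and $Z[p,b]:=a/b$ is positive real. For such polynomials $p,p_1,p_2$ and every Hurwitz polynomial $e$ we have
\begin{equation}\label{additive}
Z[p_1+p_2,b]=Z[p_1,b]+Z[p_2,b],\qquad Z[p\,ee^*,be]=Z[p,b].
\end{equation}
If all roots of $p$ lie on $\ii\mathbb R$, then $a$ and $b$ are coprime, so that $Z[p,b]$ has degree $n$ and $\Phi_{Z[p,b]}=p$.
\end{lemma}
\begin{proof}
The map $a\mapsto ab^*+a^*b$ is linear between real spaces of dimension $n+1$. Suppose that $ab^*+a^*b=0$. Since $b$ and $b^*$ are coprime, $b$ divides $a$. Thus $a=cb$ with a constant $c$, and $2cbb^*=0$ gives $c=0$. So the map is bijective, and \eqref{additive} follows from uniqueness. The function $a/b$ is analytic and bounded in the closed right half plane, and its real part on $\ii\mathbb R$ is $p/(2|b|^2)\ge0$. By the minimum principle it is positive real. Finally, a common root of $a$ and $b$ would be a root of $p$ with negative real part.
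\end{proof}

\subsection{Vertex functions}
We call a positive real function $W$ a \emph{vertex function} if $\Phi_W\not\equiv0$ and all spectral zeros lie in $\ii\mathbb R\cup\{\infty\}$. Since $\Phi_W$ is even and does not change sign on $\ii\mathbb R$, we then have
\[
\Phi_W(s)=c\,(-s^2)^\ell\prod_{j=1}^r(s^2+\omega_j^2)^2,\qquad c>0,\quad 0<\omega_1\le\dots\le\omega_r.
\]
The numbers $\omega_j$ are the \emph{frozen frequencies} of $W$. They are always counted with multiplicity, and we write $r=r(W)$. We call $W$ \emph{reduced} if neither $0$ nor $\infty$ is a spectral zero, or equivalently if $\deg W=2r$. In this case the numerator and the denominator both have degree $2r$.

By Lemma~\ref{lem:remove}, removals and inversions take vertex functions to vertex functions. Moreover, a ladder with $\deg W-2r(W)$ reactive elements leads from $W$ to a reduced vertex function with the same frozen frequencies.

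The next result uses the representation of a nonnegative polynomial by two polynomials with interlacing double roots, see \cite{KarS53}.

\begin{proposition}\label{prop:vertex}
Let $Z$ be positive real of degree $n\ge1$, without poles or zeros in $\ii\mathbb R\cup\{\infty\}$. Then either $Z$ is a reduced vertex function, or $Z=Z_1+Z_2$, where $Z_1,Z_2$ are vertex functions of degree $n$ with $r(Z_1)+r(Z_2)=n-1$.
\end{proposition}
\begin{proof}
The denominator $b$ is Hurwitz of degree $n$, and $Z=Z[\Phi_Z,b]$. By Lemma~\ref{lem:remove} we have $\deg\Phi_Z=2n$ and $\Phi_Z(0)\ne0$. Sorting the roots, we obtain
\[
\Phi_Z=g^2hh^*,
\]
where $g$ is a product of $m$ factors $s^2+\omega_j^2$ and $h$ is Hurwitz of degree $d=n-2m$. If $d=0$, then $Z$ is a reduced vertex function.

Let $d\ge1$, and let $h_e,h_o$ be the even and odd parts of $h$, so that $hh^*=h_e^2-h_o^2$. By the Hermite--Biehler theorem \cite[Chapter~XV]{Gan59}, the product $h_eh_o$ has degree $2d-1$, and its roots are simple and lie on $\ii\mathbb R$. They consist of $0$ and $d-1$ conjugate pairs. Both $g^2h_e^2$ and $-g^2h_o^2$ are nonnegative on $\ii\mathbb R$ and have degree at most $2n$. By Lemma~\ref{lem:real},
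\[
Z_1=Z[g^2h_e^2,b],\qquad Z_2=Z[-g^2h_o^2,b]
\]
are vertex functions of degree $n$ with sum $Z$, and $r(Z_1)+r(Z_2)=2m+d-1=n-1$.
\end{proof}

Let us explain the terminology. Replacing $K$ in \eqref{ham} by $K+v^Tv$, for a row vector $v$ with $v(sI-A)^{-1}B=f/b$, replaces $\Phi_Z$ by $\Phi_Z-ff^*$. Take for $f$ the one of $gh_e$, $gh_o$ that has degree $n-1$. Then this semidefinite perturbation fixes the imaginary eigenvalues of $H$ and moves all others to the axis, so it leads to a vertex in the sense of \cite{MehX23}. The proofs below use only the polynomial description.

It remains to realize reduced vertex functions, which is the subject of the next section.

\section{Removal of frozen eigenvalues}\label{sec:removal}
A frozen frequency $\omega$ of $W$ can be removed as soon as $W$ has a pole or a zero at $\ii\omega$. Such a zero may be created by a partial removal at $\infty$, provided that enough spectral zeros at $\infty$ are available. We first find a condition that guarantees this. We then show how to supply these spectral zeros, and finally count the elements.

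\subsection{An index for a purely imaginary eigenvalue}
Let $p\not\equiv0$ be a real polynomial without roots in the open right half plane. For $\omega>0$ we define its \emph{phase}
\[
\theta_p(\omega)=\sum_{p(z)=0}\arg(\ii\omega-z).
\]
Here the roots are counted with multiplicity, the arguments are taken in $[-\frac\pi2,\frac\pi2]$, and $\arg0:=\frac\pi2$.

Let $\omega$ be a frozen frequency of a vertex function $W=a/b$. Since $\Phi_W(\ii\omega)=0$, either $W$ has a pole at $\ii\omega$, or $W(\ii\omega)=\ii X_W(\omega)$ with a real number $X_W(\omega)$. We define the sign
\[
\sigma_W(\omega)=\begin{cases}
+1&\mbox{if $W(\ii\omega)$ is finite and $X_W(\omega)\ge0$},\\
-1&\mbox{otherwise}.
\end{cases}
\]

\begin{lemma}\label{lem:phase}
The phase has the following properties.
\begin{enumerate}
\item[a.] We have $\theta_{pq}=\theta_p+\theta_q$ and $\theta_p\le\frac\pi2\deg p$. The phase of $s^2+\omega_0^2$ is $0$ for $\omega<\omega_0$ and $\pi$ for $\omega\ge\omega_0$.
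\item[b.] If $p$ is Hurwitz of degree $d\ge1$, then $\theta_p$ is continuous and increases strictly from $0$ to $\frac\pi2d$ on $(0,\infty)$. The reversed polynomial $\widehat p(s)=s^dp(1/s)$ is Hurwitz, and
\[
\theta_{\widehat p}(1/\omega)=\tfrac\pi2d-\theta_p(\omega).
\]
\item[c.] If $\omega$ is a frozen frequency of a vertex function $W=a/b$, then $\theta_a(\omega)-\theta_b(\omega)=\frac\pi2\sigma_W(\omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
See the Appendix.
\end{proof}

In view of part c., the \emph{index} of a frozen frequency $\omega$ can be defined by either of the expressions
\begin{equation}\label{index}
\ind_W(\omega)=\theta_a(\omega)+\theta_b(\omega)-2\pi r(W)
=2\theta_b(\omega)+\tfrac\pi2\sigma_W(\omega)-2\pi r(W).
\end{equation}

\begin{lemma}\label{lem:index}
Let $\omega$ be a frozen frequency of a vertex function $W$.
\begin{enumerate}
\item[a.] We have $\ind_{1/W}(\omega)=\ind_W(\omega)$.
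\item[b.] If $W_1$ arises from $W$ by a full or partial removal at $\infty$ and $\sigma_{W_1}(\omega)=\sigma_W(\omega)$, then $\ind_{W_1}(\omega)=\ind_W(\omega)$.
\item[c.] If $W_1$ arises from $W$ by a full removal at $\pm\ii\omega_0$ and $\omega$ is a frozen frequency of $W_1$, then $\ind_{W_1}(\omega)\ge\ind_W(\omega)$.
\item[d.] If $W$ is reduced, then $\ind_W(\omega)\le-\frac\pi2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part a.\ follows from the first expression in \eqref{index}. Part b.\ follows from the second, because $b$ and $r(W)$ do not change.

For c.\ we again use the second expression. Since $r(W_1)=r(W)-1$, its last term increases by $2\pi$. If $\omega<\omega_0$, then the first term is unchanged and the sign term decreases by at most $\pi$, so the claim holds. If $\omega\ge\omega_0$, then the first term decreases by $2\pi$, and we have to show that $\sigma_{W_1}(\omega)\ge\sigma_W(\omega)$. This is trivial if $\sigma_W(\omega)=-1$, which includes the case $\omega=\omega_0$. If $\sigma_W(\omega)=1$, then $\omega>\omega_0$ and
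\[
X_{W_1}(\omega)=X_W(\omega)+\frac{\lambda\omega}{\omega^2-\omega_0^2}>0,
\]
so that $\sigma_{W_1}(\omega)=1$.

In case d.\ both $a$ and $b$ have degree $2r(W)$. Hence $\theta_a(\omega)$ and $\theta_b(\omega)$ are at most $\pi r(W)$. As they differ by $\frac\pi2$, their sum is at most $2\pi r(W)-\frac\pi2$.
\end{proof}

\subsection{Removal of all frequencies above a threshold}
By Lemma~\ref{lem:index}, a frequency whose index exceeds $-\frac\pi2$ cannot survive until the function is reduced, as long as the removals at $\infty$ do not change its sign. This leads to the following result.

\begin{theorem}\label{thm:ladder}
Let $Z=a/b$ be a vertex function of degree $2r+N$ with $r$ frozen frequencies, such that $b$ is Hurwitz and $\Phi_Z(0)\ne0$. Suppose that
\begin{equation}\label{cond}
\theta_b(\alpha)>\pi r
\end{equation}
for some $\alpha>0$, and let $r'$ be the number of frozen frequencies smaller than $\alpha$. Then a ladder with at most $N+3(r-r')$ reactive elements leads from $Z$ to a reduced vertex function that has exactly these $r'$ frozen frequencies.
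\end{theorem}
\begin{proof}
We start with $W=Z$ and denote by $\Omega$ the set of frozen frequencies of the current function $W$ in $[\alpha,\infty)$. We repeat the following steps as long as one of them applies.
\begin{enumerate}
\item If $W$ has a pole or a zero at $\ii\omega_0$ for some $\omega_0\in\Omega$, then we invert $W$ if necessary and fully remove the poles at $\pm\ii\omega_0$.
\item If step 1 does not apply and $\infty$ is a spectral zero, then we invert $W$ if necessary, so that it has a principal part $\lambda s$ at $\infty$. All values $X_W(\omega)$, $\omega\in\Omega$, are finite and nonzero. We replace $W$ by $W-ts$, where
\[
t=\min\bigl(\{\lambda\}\cup\{X_W(\omega)/\omega:\ \omega\in\Omega,\ X_W(\omega)>0\}\bigr)>0.
\]
\end{enumerate}

We first count the elements with the help of Lemma~\ref{lem:remove}. Step 1 uses two elements and deletes one frozen frequency in $[\alpha,\infty)$, so it occurs at most $r-r'$ times. Step 2 uses one element. If $t<\lambda$, then it creates a zero at $\ii\omega$ for some $\omega\in\Omega$ and is followed by step 1. If $t=\lambda$, then it lowers the nonnegative integer $\deg W-2r(W)$ by one. This integer is initially $N$ and is not changed by the other steps. So the process stops after using at most $N+3(r-r')$ elements.

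For the final function $W_f$ the point $\infty$ is not a spectral zero. Neither is $0$, since no step creates spectral zeros. Hence $W_f$ is reduced. Its frozen frequencies below $\alpha$ are those of $Z$.

Suppose that $W_f$ has a frozen frequency $\omega\ge\alpha$. Then $\omega$ is a frozen frequency of all intermediate functions. By \eqref{index}, \eqref{cond} and the monotonicity of $\theta_b$,
\[
\ind_Z(\omega)\ge2\theta_b(\alpha)-\tfrac\pi2-2\pi r>-\tfrac\pi2.
\]
In step 2 the number $X_W(\omega)$ is replaced by $X_W(\omega)-t\omega$. A negative value stays negative, and by the choice of $t$ a positive value stays nonnegative. Thus this removal preserves $\sigma_W(\omega)$. By parts a.--c.\ of Lemma~\ref{lem:index} the index never decreases, and so $\ind_{W_f}(\omega)>-\frac\pi2$. This contradicts part d.
\end{proof}

Note that \eqref{cond} involves only the number of frozen frequencies and not their mutual distances. This is the reason why the final bound depends only on the degree.

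\subsection{Splitting of a vertex function}
A reduced vertex function never satisfies \eqref{cond}. We therefore enlarge the denominator while keeping the frozen frequencies fixed. For an integer $N\ge1$ and $\nu>0$, let $e=e_{N,\nu}$ be the \emph{Butterworth polynomial}, i.e., the Hurwitz polynomial of degree $N$ with $e(0)=1$ and
\[
ee^*=1+(-s^2/\nu^2)^N.
\]
Its roots lie on the circle $|s|=\nu$, and $e_{N,\nu}(s)=e_{N,1}(s/\nu)$.

Let $Z=a/b$ be a reduced vertex function with $b$ Hurwitz. By \eqref{additive} we have $Z=Z_-+Z_+$, where
\begin{equation}\label{split}
Z_-=Z[\Phi_Z,\,be],\qquad Z_+=Z[(-s^2/\nu^2)^N\Phi_Z,\,be].
\end{equation}
For $N=1$ this is the splitting of Bott and Duffin, who choose $\nu$ so that one frequency can be removed from both summands. We will take $N$ proportional to the degree.

\begin{lemma}\label{lem:split}
Let $Z=a/b$ be a reduced vertex function with $r$ frozen frequencies and $b$ Hurwitz. Let $e=e_{N,\nu}$, and suppose that $\alpha,\beta>0$ satisfy
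\begin{equation}\label{twocond}
\theta_{be}(\alpha)>\pi r,\qquad \theta_{be}(\beta)<\tfrac\pi2N.
\end{equation}
Let $r_1$ be the number of frozen frequencies smaller than $\alpha$, and $r_2$ the number of those larger than $\beta$. Then $Z$ is the impedance of the series connection of two ladders that end in reduced vertex functions with $r_1$ and $r_2$ frozen frequencies. Together the ladders contain at most $2N+3(2r-r_1-r_2)$ reactive elements.
\end{lemma}
\begin{proof}
Set $q=be$. By Lemma~\ref{lem:real}, both functions in \eqref{split} are vertex functions of degree $2r+N$ with denominator $q$ and with the frozen frequencies $\omega_1,\dots,\omega_r$ of $Z$. Since $\Phi_{Z_-}(0)=\Phi_Z(0)\neq0$, Theorem~\ref{thm:ladder} applies to $Z_-$ and $\alpha$. It yields a ladder with at most $N+3(r-r_1)$ elements.

The positive real function $V(s)=Z_+(1/s)$ has degree $2r+N$ and denominator $\widehat q$. Moreover,
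\[
\Phi_V(s)=(-s^2)^{2r+N}\,\Phi_{Z_+}(1/s)=c\prod_{j=1}^r(s^2+\omega_j^{-2})^2
\]
with some $c>0$. By Lemma~\ref{lem:phase} and \eqref{twocond},
\[
\theta_{\widehat q}(1/\beta)=\pi r+\tfrac\pi2N-\theta_q(\beta)>\pi r.
\]
So Theorem~\ref{thm:ladder} applies to $V$ and $1/\beta$. It yields a ladder with at most $N+3(r-r_2)$ elements that ends in a reduced vertex function with $r_2$ frozen frequencies. The substitution $s\mapsto1/s$ interchanges inductors and capacitors, and it takes a reduced vertex function to one with the reciprocal frequencies. This gives the ladder for $Z_+$.
\end{proof}

We now apply the splitting at the median frequency.

\begin{theorem}\label{thm:vertex}
Let $k\ge0$ be an integer. A reduced vertex function with $r<2^k$ frozen frequencies has a series-parallel realization with at most $7k(r+1)$ reactive elements and at most $r+1$ resistors.
\end{theorem}
\begin{proof}
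We use induction on $r$, for all $k$ simultaneously. For $r=0$ the function is a positive constant and is realized by one resistor. Let $r\ge1$, so that $k\ge1$, and write the function as $Z=a/b$.

If $b$ is not Hurwitz, then $Z$ has poles at some $\pm\ii\omega_0\ne0$. Their removal uses two elements and leaves a reduced vertex function with $r-1$ frozen frequencies. Since $2+7kr\le7k(r+1)$, the claim follows.

Suppose now that $b$ is Hurwitz. Put $N=2r+1$ and $m=\lceil r/2\rceil$, and consider
\[
\varphi(\nu)=\theta_{be_{N,\nu}}(\omega_m)=\theta_b(\omega_m)+\theta_{e_{N,1}}(\omega_m/\nu),\qquad \nu>0.
\]
By Lemma~\ref{lem:phase} this function is continuous, and $0<\theta_b(\omega_m)<\pi r$. Its limit for $\nu\to\infty$ is therefore smaller than $\pi r$, and its limit for $\nu\to0$ is larger than $\frac\pi2N=\pi r+\frac\pi2$. Hence there is a $\nu$ with
\[
\pi r<\varphi(\nu)<\tfrac\pi2N,
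\]
and \eqref{twocond} holds with $\alpha=\beta=\omega_m$. In Lemma~\ref{lem:split} we then have $r_1\le m-1$ and $r_2\le r-m$. So $r_1,r_2\le r/2<2^{k-1}$, and $\rho:=r_1+r_2\le r-1$.

We realize the two remaining functions by the induction hypothesis. The resulting network has at most $\rho+2\le r+1$ resistors, and its number of reactive elements is at most
\[
2(2r+1)+3(2r-\rho)+7(k-1)(\rho+2).
\]
If $k=1$, then $r=1$ and $\rho=0=r-1$. If $k\ge2$, then the expression increases with $\rho$. In both cases it is bounded by its value at $\rho=r-1$, which is $7k(r+1)-2$.
\end{proof}

\subsection{Realization of general positive real functions}
Together with the reduction of Section~\ref{sec:classical}, this gives the main result.

\begin{theorem}\label{thm:main}
Every rational positive real function of degree $n\ge1$ is the impedance of a series-parallel network with at most $n+1$ resistors and at most
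\[
M(n)=7(n+1)\lfloor\log_2n\rfloor+2
\]
inductors and capacitors.
\end{theorem}
\begin{proof}
As long as the function has a pole or a zero in $\ii\mathbb R\cup\{\infty\}$, we invert if necessary and carry out a full removal. This uses one reactive element per unit of degree. If the process ends with zero or a constant, then we have used $n\le M(n)$ reactive elements and need at most one resistor.

Otherwise we have used $n-d$ elements and are left with a function $Z$ of degree $d\ge1$ to which Proposition~\ref{prop:vertex} applies. Since $M(n)-n$ is increasing, it suffices to realize $Z$ with at most $M(d)$ reactive elements and $d+1$ resistors. Put $k=\lfloor\log_2d\rfloor$. A vertex function of degree $d$ has at most $d/2<2^k$ frozen frequencies.

If $Z$ is a reduced vertex function, then the claim follows from Theorem~\ref{thm:vertex}. Otherwise $Z=Z_1+Z_2$ with vertex functions of degree $d$ and $r(Z_1)+r(Z_2)=d-1$. The two ladders that lead to reduced vertex functions use
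\[
(d-2r(Z_1))+(d-2r(Z_2))=2
\]
elements. By Theorem~\ref{thm:vertex}, the two reduced functions together need at most $7k(d+1)$ reactive elements and $d+1$ resistors. We connect the networks for $Z_1$ and $Z_2$ in series.
\end{proof}

For $n=12$ we have $M(n)=275$, compared with $5(2^{n/2}-1)=315$. For $n=100$ we have $M(n)=4244$, compared with more than $5\cdot10^{15}$.

With a larger $N$, all frozen frequencies can be removed in a single splitting. This gives a linear bound when they lie in a band of fixed relative width.

\begin{theorem}\label{thm:band}
A reduced vertex function with frozen frequencies $\omega_1\le\dots\le\omega_r\le\kappa\omega_1$ has a series-parallel realization with at most two resistors and at most $(16+10\sqrt\kappa)r+2$ reactive elements. Every rational positive real function has a series-parallel realization with at most four resistors.
\end{theorem}
\begin{proof}
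Imaginary poles can be removed with two elements per frequency, so we may assume that $r\ge1$ and that the denominator $b$ is Hurwitz. The roots $z$ of $e_{N,1}$ have modulus one and satisfy
\[
\sum_z|\re z|=\sum_{j=1}^N\sin\frac{(2j-1)\pi}{2N}=\frac1{\sin\frac{\pi}{2N}}\ge\frac{2N}{\pi}.
\]
The derivative of $\arg(\ii\omega-z)$ with respect to $\omega$ is $|\re z|/|\ii\omega-z|^2\ge|\re z|/(1+\omega)^2$. Integration gives
\[
\theta_{e_{N,1}}(\omega)\ge\frac{2N}{\pi}\,\frac{\omega}{1+\omega}.
\]
Take $N=\lceil5r(1+\sqrt\kappa)\rceil$, $\nu=\sqrt{\omega_1\omega_r}$ and $e=e_{N,\nu}$. Since $\omega_1/\nu\ge1/\sqrt\kappa$, we obtain $\theta_e(\omega_1)\ge10r/\pi>\pi r$. The polynomial $e_{N,1}$ has the same roots as its reversal, so Lemma~\ref{lem:phase} gives $\theta_e(\omega_r)=\frac\pi2N-\theta_e(\omega_1)<\frac\pi2N-\pi r$. As $0<\theta_b<\pi r$, condition \eqref{twocond} holds with $\alpha=\omega_1$ and $\beta=\omega_r$. Then $r_1=r_2=0$ in Lemma~\ref{lem:split}. Both ladders end in a resistor, and they contain at most $2N+6r\le(16+10\sqrt\kappa)r+2$ reactive elements.

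The second assertion follows by using the first in place of Theorem~\ref{thm:vertex} in the proof of Theorem~\ref{thm:main}.
\end{proof}

The following small example shows one splitting in full. At this degree the Bott--Duffin network is still the smaller one.

\begin{example}
Let
\[
Z(s)=\frac{s^2+\frac14s+\frac12}{s^2+2s+2},\qquad \Phi_Z=2(s^2+1)^2.
\]
Then $r=1$, $\omega_1=1$ and $Z(\ii)=\ii/4$, so no removal is possible. For $N=3$ and $\nu=1$ we have $e=s^3+2s^2+2s+1$ and
\[
q=be=s^5+4s^4+8s^3+9s^2+6s+2,\qquad \theta_q(1)=\pi+\arctan\tfrac13.
\]
Thus \eqref{twocond} holds with $\alpha=\beta=1$. The summands are
\[
Z_-=\frac{71s^4+284s^3+534s^2+503s+390}{780\,q},\qquad
Z_+=\frac{s(195s^4+421s^3+514s^2+354s+118)}{195\,q}.
\]
The function $1/Z_-$ has the principal part $\frac{780}{71}s$ at $\infty$ and the value $\frac{780}{73}\ii$ at $\ii$. So the process in Theorem~\ref{thm:ladder} begins with a partial removal with $t=\frac{780}{73}$. Writing $[w_1,w_2,\dots]$ for the continued fraction $1/(w_1+1/(w_2+\cdots))$, we obtain
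\begin{align*}
Z_-&=\Bigl[\tfrac{780}{73}s,\ \ \tfrac{5329}{35880}\,\tfrac{s}{s^2+1},\ \ \tfrac{23}{73}s,\ \ \tfrac4{23}s,\ \ s+4\Bigr],\\
Z_+&=\Bigl[\tfrac{195}{67s},\ \ \tfrac{4489}{3705}\,\tfrac{s}{s^2+1},\ \ \tfrac{152}{201s},\ \ \tfrac{18}{19s},\ \ \tfrac1{3s}+1\Bigr].
\end{align*}
All coefficients are positive, and each ladder has $N+3=6$ reactive elements and ends in one resistor.
\end{example}

\section{Conclusion}
The exponential size of the Bott--Duffin networks is not inherent in transformerless synthesis. After all eigenvalues of the Hamiltonian matrix have been moved to the imaginary axis, a splitting of linear cost replaces one realization problem by two problems of at most half the size. The worst-case number of reactive elements needed in degree $n$ therefore lies between $n$ and $7(n+1)\log_2n+2$, both for series-parallel and for arbitrary networks.

We have not decided whether the logarithmic factor is necessary. The results also concern only the number of elements and give no bound on the spread of their values.

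\section*{Appendix}
\emph{Proof of Lemma~\ref{lem:phase}.}
The first two statements in part a.\ are immediate from the definition. For $s^2+\omega_0^2$, the root $-\ii\omega_0$ contributes $\frac\pi2$. The root $\ii\omega_0$ contributes $-\frac\pi2$ if $\omega<\omega_0$ and $\frac\pi2$ if $\omega\ge\omega_0$.

For part b., a root $z=-x+\ii y$ with $x>0$ contributes $\arctan((\omega-y)/x)$. This function is continuous and strictly increasing, with limit $\frac\pi2$ as $\omega\to\infty$. At $\omega=0$ the contributions sum to zero, because the roots are symmetric about the real axis. The roots of $\widehat p$ are the numbers $1/z$, so $\widehat p$ is Hurwitz of degree $d$. We may assume that $p$ has a positive leading coefficient. Then so does $\widehat p$, because $p(0)>0$. From
\[
\widehat p(\ii/\omega)=(\ii/\omega)^d\,\overline{p(\ii\omega)}
\]
we see that $\theta_{\widehat p}(1/\omega)$ and $\frac\pi2d-\theta_p(\omega)$ are both continuous arguments of $\widehat p(\ii/\omega)$. Both tend to $0$ as $\omega\to\infty$, so they are equal.

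For part c., Proposition~\ref{prop:brune} shows that $a$ and $b$ have no roots in the open right half plane and that their leading coefficients have the same sign. Hence, for $\re s>0$,
\[
\sum_{a(z)=0}\arg(s-z)-\sum_{b(z)=0}\arg(s-z)
\]
is a continuous argument of $W(s)$. It vanishes for real $s>0$. Since $\re W(s)>0$, it is the argument in $(-\frac\pi2,\frac\pi2)$. Passing to the boundary, we get
\[
\theta_a(\omega')-\theta_b(\omega')=\arg W(\ii\omega')\in[-\tfrac\pi2,\tfrac\pi2]
\]
for all $\omega'>0$ with $a(\ii\omega')b(\ii\omega')\ne0$.

Now let $\omega'$ decrease to $\omega$. By the convention $\arg0=\frac\pi2$, the left side tends to $\theta_a(\omega)-\theta_b(\omega)$. If $W(\ii\omega)$ is finite and nonzero, then the right side tends to $\pm\frac\pi2$ according to the sign of $X_W(\omega)$. If $W$ has a pole at $\ii\omega$, then by \eqref{parts}
\[
W(\ii\omega')=\frac{\lambda}{2\ii(\omega'-\omega)}+\mathcal O(1),\qquad\lambda>0,
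\]
and the limit is $-\frac\pi2$. If $W(\ii\omega)=0$, then the same argument for $1/W$ shows that the limit is $\frac\pi2$. In all cases it equals $\frac\pi2\sigma_W(\omega)$. \qed

\end{document}
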